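\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\C{\mathbf C}\def\V{\mathbf V}
\def\OO{\mathscr O}\def\G{\mathscr G}\def\B{\mathscr B}\def\HH{\mathscr H}
\def\M{\mathscr M}\def\F{\mathscr F}\def\Y{\mathscr Y}\def\CC{\mathscr C}
\def\VV{\mathbb V}\def\MM{\mathbb M}\def\PP{\mathbb P}\def\bP{\mathbf P}
\def\eps{\varepsilon}\def\ga{\mathfrak a}\def\gm{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spd}{Spd}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\JL{\mathrm{JL}}
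\def\Rep{\mathrm{Rep}}\def\Div{\mathrm{Div}}\def\ab{\mathrm{ab}}\def\Iw{\mathrm{Iw}}

\begin{document}
\title[Integral factorization for the Drinfeld tower]{Integral factorization of the $p$-adic \'etale cohomology of the Drinfeld tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colmez, Dospinescu and Nizio{\l} factorized the rational $p$-adic \'etale cohomology of each covering of Drinfeld's half-plane over $\Q_p$. We prove a factorization with integral and torsion coefficients, at infinite level, over the whole pseudo-deformation ring. It holds for every prime and every block, up to a finite group killed by $2$ when $p=2$ and the block contains a character. For all but finitely many blocks we compute the resulting lattice at each finite level, in terms of anticyclotomic Iwasawa cohomology and Bloch--Kato subgroups.
\end{abstract}
\maketitle

\section*{Introduction}
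Let $G=\GL_2(\Q_p)$, let $\check G$ be the unit group of the non-split quaternion algebra $D$ over $\Q_p$, and let $\G$ be the absolute Galois group of $\Q_p$. Write $\M_n^p$ for the $n$-th covering of Drinfeld's half-plane, divided by the central element $p$. For $p>3$ and a large enough finite extension $L/\Q_p$, Colmez, Dospinescu and Nizio{\l} proved \cite[Th.~0.1]{CDN} that
\begin{equation}\label{cdn}
H^1(\M^p_{n,\overline\Q_p},L(1))\simeq\bigoplus_M\Big(\widehat{\bigoplus_\B}\ \boldsymbol\Pi^*(\rho_{\B,M})\otimes\rho_{\B,M}\otimes\check R_{\B,M}\Big)\otimes_L\JL(M).
\end{equation}
Here $M$ runs over the special and supercuspidal types of level $\le n$, $\B$ runs over the blocks of mod $p$ representations of $G$, and $\rho_{\B,M}$ is the universal representation over the Kisin ring $R_{\B,M}$.

Their proof splits the cohomology under $\check G$, and then uses that $R_{\B,M}$ is a product of principal ideal domains. Both steps require $p$ to be inverted. Thus \eqref{cdn} does not see the lattice, or the congruences between different $M$, and it does not pass to the completed cohomology of the tower. The integral multiplicity module is introduced in \cite[\S5.3.2]{CDN}, where its description is left open. This article addresses these questions.

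\subsection{The main results}
Let $p$ be any prime. Let $\OO$ be the ring of integers of $L$, $\varpi$ a uniformizer and $k$ the residue field. We write $X^\vee$ for the Pontryagin dual and $\eps$ for the cyclotomic character, and we put $\check G_n=1+\gm_D^n$. Fix a character $\zeta:\Q_p^\times\to\OO^\times$ of finite order with $\zeta(p)=1$; these are the central characters that occur in \eqref{cdn}. The level $n\ge1$ is always such that $\zeta$ is trivial on $\check G_n\cap\Q_p^\times$. Put
$$\HH_n=\varinjlim_{[K:\Q_p]<\infty,\ j}H^1\big(\M^p_{n,K},(p^{-j}\OO/\OO)(1)\big)^\zeta,\qquad \HH_\infty=\varinjlim_n\HH_n,$$
where cohomology is \'etale and the superscript denotes the part on which the centre of $G$ acts by $\zeta^{-1}$. So $\HH_n[p^j]$ is the cohomology modulo $p^j$. The Tate module $T_p\HH_n$ is the natural lattice in the $\zeta$-part of \eqref{cdn}, and $T_p\HH_\infty$ is the completed cohomology. For $n\le\infty$ we have $\HH_n=\bigoplus_\B\HH_{n,\B}$, over the blocks with central character $\zeta$.

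\begin{theo}\label{A}
For every block $\B$ there is a compact $Z_\B[\check G]$-module $N_\B$, of finite type over $Z_\B[[\check G_1]]$, and a $Z_\B[G\times\G\times\check G]$-linear map
$$\bP_\B\otimes_{Z_\B}N_\B^\vee\longrightarrow\HH_{\infty,\B}.$$
It is an isomorphism unless $p=2$ and $\B$ contains a character. In that case its kernel and cokernel are finite and killed by $2$. In particular, for $p>2$,
$$\HH_\infty\simeq\bigoplus\nolimits_\B\bP_\B\otimes_{Z_\B}N_\B^\vee .$$
\end{theo}

The objects in this statement are the following.

$\bullet$ $J_\B$ is the injective envelope of $\bigoplus_{\pi\in\B}\pi$, $P_\B=J_\B^\vee$ and $E_\B=\End_G(J_\B)$. The centre $Z_\B$ of $E_\B$ has dimension $4$. For $p\ge5$, and for all $p$ after inverting $p$, it is the pseudo-deformation ring with determinant $\zeta\eps$ of the semisimple representation $\rho_\B$ attached to $\B$.

$\bullet$ Let $\V$ be Colmez's functor. Put $\VV_\B=\V(J_\B)^\vee$ and
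$$\VV_\B^\diamond=\Hom_{Z_\B}(\VV_\B,Z_\B),\qquad \bP_\B=P_\B\otimes_{E_\B}\VV_\B^\diamond .$$
This $G\times\G$-module is defined without reference to the tower. Its fibre at an absolutely irreducible $\rho$ of characteristic $0$ is $\boldsymbol\Pi(\rho)^*\otimes\rho$. It exists even though $Z_\B$ need not carry a universal representation.

$\bullet$ The groups $G$ and $\G$ act trivially on $N_\B$. This single module replaces all the factors $\check R_{\B,M}\otimes\JL(M)$ of \eqref{cdn}, as the next theorem shows.

\smallskip
Let $N_{\B,n}$ be the $\check G_n$-coinvariants of $N_\B$; it is a finite $Z_\B$-module. Let $S^1$ be Scholze's functor, twisted by $\eps$.

\begin{theo}\label{Bth}
{\rm(i)} For every block, $\HH_{n,\B}\to\HH_{\infty,\B}^{\check G_n}$ has finite kernel and cokernel. For $L$ large enough,
$$N_{\B,n}[1/p]\simeq\bigoplus\nolimits_M R_{\B,M}\otimes_L\JL(M)^*,$$
where $M$ runs over the supercuspidal types of level $\le n$ and central character $\zeta$.

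{\rm(ii)} If $\B$ contains no character, $N_{\B,n}$ has no $p$-torsion and, for all $j$,
$$\HH_{n,\B}\simeq\bP_\B\otimes_{Z_\B}N_{\B,n}^\vee,\qquad \HH_{n,\B}[p^j]\simeq\bP_\B\otimes_{Z_\B}(N_{\B,n}/p^j)^\vee .$$

{\rm(iii)} If $\B$ contains no character, then $S^1(\pi)^\vee\simeq\V(\pi)^\vee\otimes_{Z_\B}N_\B$, functorially for $\pi$ of finite length in the block.
\end{theo}

It remains to identify the lattice $N_{\B,n}$. Let $F=\Q_{p^2}\subset D$, and let $\Lambda$ be the quotient of $\OO[[F^\times/p^\Z]]$ by the relations $[a]=\zeta(a)$, $a\in\Q_p^\times$. Through class field theory, let $\G_F$ act on $\Lambda$ by the inverse of the tautological character. Let $A_\B$ be the torsion-free Cayley--Hamilton algebra of $\rho_\B$, with $\G$ acting by left multiplication, and put
$$H^1_{\Iw}=H^1(F,A_\B\widehat\otimes_\OO\Lambda).$$
Let $\mathscr X_n$ be the set of pairs $(\rho,\xi)$, where $\rho$ is an $\overline L$-point of $R_{\B,M}$ for some $M$ as in (i), and $\xi$ is a character of $F^\times$ occurring in $\JL(M)$. By Tunnell and Saito, the last condition is the vanishing of a local sign defined by a root number.

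\begin{theo}\label{Cth}
Suppose that $\B$ is not supersingular and contains no character; this excludes only finitely many blocks. There are isomorphisms of $Z_\B[\G\times F^\times]$-modules $\VV_\B\otimes_{Z_\B}N_\B\simeq H^1_{\Iw}$ and
$$\VV_\B\otimes_{Z_\B}N_{\B,n}\simeq\mathrm{Im}\Big(H^1_{\Iw}\longrightarrow\prod_{(\rho,\xi)\in\mathscr X_n}\frac{H^1(F,\End(\rho)\otimes\xi^{-1})}{H^1_f(F,\End(\rho)\otimes\xi^{-1})}\Big).$$
Cohomology is taken for left multiplication on $\End(\rho)$, and the remaining action of $\G$ comes from right multiplication.
\end{theo}

The left-hand side is the dual of the integral multiplicity module of \cite[\S5.3.2]{CDN}, with central character fixed. As a $Z_\B[F^\times]$-module it is $N_{\B,n}^{\oplus4}$. By the Krull--Schmidt theorem, Galois cohomology therefore determines $\HH_{n,\B}$ as a $G\times\G\times F^\times$-module.

\begin{rema}
(i) For the finitely many remaining blocks we prove the factorization, but we have no formula for $N_\B$ in terms of Galois cohomology.

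(ii) Theorem \ref{Bth}(ii) fails for $\zeta=1$ and the block of the trivial representation. Indeed $N_{\B,n}[1/p]$ has no special constituent, while $\HH_n$ contains the cohomology of the half-plane. This is why Theorem \ref{A} is stated at infinite level.
\end{rema}

\subsection{Earlier work}
Vanhaecke \cite{Va} extended \eqref{cdn} to local systems of higher weight, again with $p$ inverted. Chojecki and Knight \cite{CK} use the completed cohomology of the tower to define a $p$-adic Jacquet--Langlands correspondence. For supersingular blocks, our argument is Scholze's typicity argument \cite[\S5]{Sch} once Proposition \ref{CH} is known. Most of the work concerns the other blocks.

For $p\ge5$ and generic $\bar\rho$, Hu and Wang \cite{HW}, building on Pa\v sk\=unas \cite{P2}, proved by patching that $S^1(\pi(\bar\rho))=\bar\rho\otimes\JL(\bar\rho)$, with $\JL(\bar\rho)$ depending only on $\bar\rho^{\rm ss}$. This is the closed fibre of Theorem \ref{Bth}(iii) in those cases. Submodules of Iwasawa cohomology cut out by $H^1_f$ at characters of a given sign go back to Rubin; see \cite{BKNO,FW}. We use the rational results of \cite{CDN} as an input.

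\subsection{The proofs}
Theorem \ref{A} is a statement about $\MM=S^1(J_\B)^\vee$, and its proof has three steps.

$\bullet$ We embed representations of $G$ in spaces of functions on $\Gamma\backslash G$, with $\Gamma$ a free cocompact lattice. This reduces the vanishing statements we need to proper curves, and shows that $\MM$ is determined by its restriction to the complement of a closed subset of codimension $2$ in $\Spec Z_\B$.

$\bullet$ On the irreducible locus $A_\B$ is an Azumaya algebra, and $\MM$ factors by Morita theory.

$\bullet$ The reducible locus is a divisor. Along it, $\MM$ factors because $\G$ acts on $S^1$ of a principal series through a character. This follows from the geometric simple connectedness of the Fargues--Fontaine curve.

The isomorphism of Theorem \ref{Cth} is given by restriction to a CM point.

\section{Representations of $\GL_2(\Q_p)$}
\subsection{Blocks}\label{blocks}
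Let $\Rep$ be the category of smooth $\OO[G]$-modules with central character $\zeta$ that are unions of submodules of finite length. It contains the admissible ones \cite[Th.~2.3.8]{Em}. Its objects of finite length are admissible and finitely presented \cite[\S1.2.3]{CDN}. We write $\SL_2$ for $\SL_2(\Q_p)$. Class field theory is normalized so that $\eps(x)=x|x|$.

We fix a block $\B$ and drop it from the notation. By \cite[Rem.~1.14]{CDN} we may assume that its members are absolutely irreducible, and we enlarge $L$ when convenient. The module $J$ is $\varpi$-divisible, and it is injective among all smooth torsion representations with central character $\zeta$ \cite[Prop.~5.16, Cor.~5.19]{P1}. The functors $\Hom_G(P,-)$ and $P\otimes_E-$ are inverse equivalences between duals of finite length objects of the block and left $E$-modules of finite length. We extend them to inductive limits.

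Let $J'=eJ$ be the sum of the injective envelopes of the infinite-dimensional members of $\B$, where $e\in E$ is an idempotent. Put $P'=J'^\vee$, $E'=eEe$ and $\VV'=\V(J')^\vee$. Actions on Pontryagin duals are written on the right. Let $\ga\subset Z$ be the annihilator of $E/EeE$. The modules over $E/EeE$ correspond to the representations on which $\SL_2$ acts trivially, so $\ga$ kills all of these. As $\Q_p^\times\SL_2$ has finite index in $G$, the ring $Z/\ga$ is finite over $\OO$. It is zero if $\B$ contains no character.

Let $R^{\rm ps}$ be the pseudo-deformation ring of $\rho_\B$ with determinant $\zeta\eps$, and let $T$ be the universal pseudo-character. Let $A$ be the largest $\OO$-torsion-free quotient of $R^{\rm ps}[[\G]]$ in which
\begin{equation}\label{rel}
g+\zeta\eps(g)g^{-1}=T(g)\qquad(g\in\G).
\end{equation}
These relations are equivalent to the Cayley--Hamilton identity.

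\begin{theo}[Pa\v sk\=unas, Pa\v sk\=unas--Tung; {\cite[Th.~1.2--1.4, Cor.~1.5, \S4]{PT}}]\label{PT}
The ring $Z$ is local, reduced and $\OO$-flat. The rings $Z$, $E$ and $A$ are finite over $R^{\rm ps}$, and $Z[1/p]=R^{\rm ps}[1/p]$. The module $\VV'$ is free over $E'$, of rank $2$ if $\B$ is supersingular and of rank $1$ otherwise. The map $\OO[[\G]]\to A$ is surjective, and the Galois action identifies $A$ with $\End_{E'}(\VV')^{\rm op}$.
\end{theo}

We have $\dim Z=4$ \cite[\S5]{BIP}. If $\gm$ is the maximal ideal of $Z$, then $J[\gm]$ has finite length. If $\B$ is supersingular, then $E=Z$ and $A=\mathrm M_2(Z)$.

Let $B$ be the upper triangular subgroup of $G$. For a discrete torsion $\OO[[\G^\ab]]$-module $U$, put
$$I(U)=\Ind_B^GU,\qquad\text{where }\begin{pmatrix}a&*\\0&d\end{pmatrix}\text{ acts on $U$ by }\zeta(a)\eps(a/d)[d/a].$$
If $\chi_1\chi_2=\zeta\eps$, then $I(\chi_1)$ is the representation $I(\chi_1,\chi_2)$ of \cite{CDN}. If $U^\vee$ is a noetherian quotient ring of $\OO[[\G^\ab]]$, there is an isomorphism of $U^\vee[\G]$-modules
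\begin{equation}\label{VI}
\V(I(U))\simeq U.
\end{equation}
For characters, modulo $p$ or $p$-adic, this is Colmez's computation \cite{Co}. If $U^\vee$ is the deformation ring of a character, exactness shows that $\V(I(U))^\vee$ is free of rank one over it. The Galois action is then determined at the points of characteristic $0$, since that ring is reduced and $\OO$-flat. The general case follows by exactness.

\subsection{Regular sequences}
In the rest of this chapter, $\B$ is not supersingular. The next proof is a case of the miracle flatness argument of Gee and Newton \cite[Prop.~A.30]{GN}.

\begin{lemm}\label{reg}
Every system of parameters of $Z$ is a regular sequence on $P$ and on $E$.
\end{lemm}
\begin{proof}
Let $K_0$ be a uniform open subgroup of $\SL_2(\Z_p)$. Since $J$ is injective, $P$ is projective over $\OO[[K_0]]$. For the same reason, $(P/\varpi)_{K_0}$ is a successive extension of modules $\Hom_G(\text{c-}\!\Ind\sigma,J)^\vee$, with $\sigma$ a Serre weight.

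The representation $\text{c-}\!\Ind\sigma$ is free over its Hecke algebra $k[X]$. Its quotients by non-zero polynomials have finite length, and they are cofinal among its quotients of finite length \cite[proof of Prop.~1.17]{CDN}. So each of the above modules is zero, or finite free over $k[[f]]$ for a suitable polynomial $f$. It is also finite over $Z$, because $J[\gm]$ is admissible. Hence $(P/\varpi)_{K_0}$ is a Cohen--Macaulay $Z$-module of dimension $1$. Choose $s\in\gm$ regular on it. Then $P$ is finite free over $\Omega=\OO[[s]][[K_0]]$, which is Auslander regular of dimension $5$.

Let $C_\bullet$ be the Koszul complex on $P$ of a system of parameters; it has length $4$. Its homology groups are dual to successive extensions of finitely many subquotients of principal series. So they have dimension $\le1$ over $\Omega$, that is, grade $\ge4$. It follows that $\Hom_\Omega(C_\bullet,\Omega)$ is a resolution of $\Ext^4_\Omega(H_0(C_\bullet),\Omega)$. This module has grade $\ge4$ by the Auslander condition. Dualizing again shows that $C_\bullet$ has no higher homology. Now apply the exact and faithful functor $\Hom_G(P,-)$, and use that $E$ is finite over the local ring $Z$.
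\end{proof}

\subsection{The algebra $A$ outside codimension two}
\begin{lemm}\label{alg}
There are $f_1,f_2\in\ga$, forming part of a system of parameters of $Z$, such that every prime $\mathfrak p\not\supset(f_1,f_2)$ satisfies one of the following conditions.

{\rm(a)} $A_{\mathfrak p}$ is an Azumaya algebra of rank $4$ over $Z_{\mathfrak p}$.

{\rm(b)} $\mathfrak p$ is in the image of $\Spec R$, for a flat $Z$-algebra $R$ with the following property. The algebra $A_R$ has a basis $e_1,e_2,b,c$, where $e_1,e_2$ are complementary idempotents, $b\in e_1A_Re_2$, $c\in e_2A_Re_1$, and
$$bc=te_1,\qquad cb=te_2$$
for some $t\in R$ dividing $f_1$.

If $\B$ contains no character, $A$ is free of rank $4$ over $Z$.
\end{lemm}
\begin{proof}
The largest commutative quotient $A^\ab$ of $A$ is a quotient of $\OO[[\G^\ab]]$. So $\dim A^\ab\le3$ and $\dim A^\ab/\varpi\le2$. Let $\Sigma\subset\Spec Z$ be the union of $V(\ga)$, the support of $A^\ab/\varpi$, and the closures of the finitely many points $\chi_1\oplus\chi_2$ of characteristic $0$ with $\chi_1/\chi_2\in\{1,\eps^{\pm1}\}$. Then $\dim\Sigma\le2$. Prime avoidance gives $f_1,f_2\in\ga$ which vanish on $\Sigma$, form part of a system of parameters, and satisfy $f_1A^\ab=0$. By Lemma \ref{reg}, $f_1$ is not a zero divisor in $Z$.

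Outside the support of $A^\ab$ the pseudo-character is absolutely irreducible, and (a) holds by \cite[Cor.~2.23]{Ch}. Any other $\mathfrak p\notin\Sigma$ specializes to a closed point $x\notin\Sigma$ of the Jacobson scheme $\Spec Z[1/p]$, with $T_x=\chi_1+\chi_2$. Let $R$ be the completed local ring at $x$, with its residue field extended to contain the values of the $\chi_i$.

As $\chi_1\ne\chi_2$, the algebra $A_R$ is a generalized matrix algebra \cite[Th.~1.4.4]{BC}. By Tate's theorems, $\Ext^1_\G(\chi_i,\chi_j)$ is a line for $i\ne j$. So the off-diagonal entries are cyclic \cite[Th.~1.5.5]{BC}; let $b$ and $c$ be generators, and put $t=T(bc)$. Then $A_R^\ab=(R/t)^2$, so $t$ divides $f_1$. Hence $t$ is not a zero divisor, and $Rb$ and $Rc$ are free. This proves (b).

Suppose that $\B$ contains no character. As $Z$ is reduced and $A$ has generic rank $4$, it suffices to generate $A$ by four elements. If $\rho_\B$ is not scalar, the preceding argument applies at the closed point. If it is scalar, then $p>2$ and, after a twist, $\G\to A^\times$ factors through the maximal pro-$p$ quotient of $\G$. That group has two generators $g,h$, and $1,g,h,gh$ span $A$ by \eqref{rel}.
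\end{proof}

\section{Scholze's functor and the Drinfeld tower}
\subsection{Reminders}
Let $\M_\infty$ be the perfectoid limit over $\C_p$ of the Drinfeld tower, or equivalently of the Lubin--Tate tower. It is the $G$-torsor over $\PP^1_{\C_p}$ of bases of the rational Tate module of the universal $p$-divisible group. For $\pi\in\Rep$, let $\F_\pi$ be the associated sheaf and put
$$S^i(\pi)=H^i(\PP^1_{\C_p},\F_\pi)(1).$$
Thus $\F_{\eta\circ\det}$ is the Galois character $\eta$, in agreement with \cite[Th.~5.8]{CDN}. The usual normalizations of the Weil descent datum differ by powers of the central element $p$, which acts trivially here.

By \cite{Sch} (see \cite[Th.~3.1]{CDN}), $S^i(\pi)$ is a smooth $\G\times\check G$-module. It is $\check G$-admissible if $\pi$ is admissible, it vanishes for $i>2$, and $S^0(\pi)=\pi^{\SL_2}(1)$. The $S^i$ commute with filtered colimits. Finally, $S^2$ vanishes on principal series and on twists of the Steinberg representation (\cite{Lu}, \cite[Th.~5.3.1]{JoL}). We put
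$$\MM=S^1(J)^\vee,\qquad\MM'=S^1(J')^\vee=\MM e.$$

\subsection{Principal series}\label{geom}
The quotient of the tower by $B$ was studied in \cite{Lu,JoL,HM}. We need it together with its Galois action.

We work with diamonds over $\overline{\mathbf F}_p$. Let $\M$ be the space of pairs $(s_1,s_2)$ of sections of $\OO(1/2)$ on the Fargues--Fontaine curve with $s_1\wedge s_2\ne0$. The divisor of $s_1\wedge s_2$ defines a map $\M\to\Div^1$. By \cite[\S6]{SW1},
$$\M_\infty=\M\times_{\Div^1}\Spd\C_p,$$
and the Weil group acts on the second factor.

Let $Y$ be the space of non-zero sections of $\OO(1/2)$. This bundle is the direct image of $\OO(1)$ from the curve attached to $F=\Q_{p^2}$. So $Y$ is the Lubin--Tate $F^\times$-torsor over $\Div^1_F$ \cite[\S II.2.1]{FS}. Hence $\Y=Y/\Q_p^\times$ is the inverse limit of the finite \'etale covers of $\Div^1$ defined by the abelian extension of $F$ with group $F^\times/\Q_p^\times$.

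By stability, a non-zero section $s_1$ vanishes nowhere. It gives an exact sequence $0\to\OO\to\OO(1/2)\to\OO(1)\to0$. Since $H^1(\OO)$ vanishes pro-\'etale locally, $s_2\mapsto s_1\wedge s_2$ is a $\Q_p$-torsor over the space of sections of $\OO(1)$. Therefore
\begin{equation}\label{MB}
\M/B=\Y\times\Div^1.
\end{equation}
The $\Q_p^\times$-torsors attached to the characters $a$ and $\det$ of $B$ are pulled back from $Y\to\Y$ and from the Lubin--Tate torsor of $\Div^1$, respectively.

\begin{prop}\label{PS}
The group $\G$ acts on $S^1(I(U))$ through its action on $U$.
\end{prop}
\begin{proof}
We may assume that $U$ is finite. The group $B$ acts on $U$ by the product of $\zeta\eps^2(a)[a]^{-2}$ and $\eps(\det)^{-1}[\det]$. The first factor defines a local system $\mathbb L_U$ on $\Y$. The second, after the Tate twist, is the action of the Weil group on $U$.

The map $\M_\infty/B\to\PP^1_{\C_p}$ has profinite fibre $G/B$, and the total direct image of the sheaf attached to $U$ is $\F_{I(U)}$ \cite[\S5]{JoL}. So
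$$S^1(I(U))=H^1(\Y\times\Spd\C_p,\mathbb L_U),$$
where the Weil group acts both on $\Spd\C_p$ and on $U$.

Now $\Div^1$ and $\Div^1\times\Spd\C_p$ have the same finite \'etale covers, namely those coming from $\Spec\Q_p$ (\cite[Th.~8.6.1]{FF}, \cite[\S16.3]{SW2}). Passing to the limit, we find that
\begin{equation}\label{pull}
H^1(\Y,\mathbb L_U)\longrightarrow H^1(\Y\times\Spd\C_p,\mathbb L_U)
\end{equation}
is bijective. So the action on $\Spd\C_p$ is trivial on cohomology.
\end{proof}

\subsection{Injective representations}
Put $\Delta_n=\check G_n/(\check G_n\cap\Q_p^\times)$. The sheaf $\F_\pi(1)$ is $\Delta_n$-equivariant; let $h_n^q(\pi)$ be its equivariant cohomology. By \cite[\S2]{Sch}, $h^q_n$ commutes with filtered colimits, $S^q=\varinjlim_nh_n^q$, and there is a spectral sequence
$$H^a(\Delta_n,S^b(\pi))\Rightarrow h_n^{a+b}(\pi).$$

\begin{prop}\label{eff}
We have $h_n^q(J)=h_n^q(J[\varpi])=0$ for $q\ge2$.
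\end{prop}
\begin{proof}
Let $\pi\in\Rep$ have finite length and be killed by $\varpi^j$. We embed $\pi$ in an object $\tilde\pi$ of $\Rep$, killed by $\varpi^j$, with $h_n^q(\tilde\pi)=0$ for $q\ge2$. This suffices. Indeed an inclusion of $\pi$ in $J$, or in $J[\varpi]$ when $j=1$, extends to $\tilde\pi$, so it induces zero on $h_n^q$.

\smallskip\noindent$\bullet$ {\it Step 1: the embedding.}
Let $\Gamma\subset G$ lift a torsion-free cocompact lattice of $\mathrm{PGL}_2(\Q_p)$. It is free on finitely many elements $\gamma_i$, and $\pi$ is a finitely presented $\OO[\Gamma]$-module. We adapt Marshall Hall's argument for the separability of subgroups of free groups.

Let $W_0\subset\pi$ be spanned by the translates of the generators by all words of length $\le r$. Take $r$ so large that the relations involve only such words, and that $W_0$ contains $\pi^{K_0}$ for some open pro-$p$ subgroup $K_0$ of $G$. Embed $W_0$ in a finite free $\OO/\varpi^j$-module $W$. Since $\OO/\varpi^j$ is self-injective, each isomorphism
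$$\gamma_i:W_0\cap\gamma_i^{-1}W_0\to\gamma_iW_0\cap W_0$$
extends to an automorphism of $W$. This makes $W$ a $\Gamma$-module in which the relations of $\pi$ hold. We obtain a $\Gamma$-equivariant map $\pi\to W$ which is the identity on $W_0$. The induced map
$$\pi\to\pi_\Gamma:=\Ind_{\Gamma\Q_p^\times}^G(W\otimes\zeta)$$
is injective on $\pi^{K_0}$, hence injective. The representation $\pi_\Gamma$ is admissible.

\smallskip\noindent$\bullet$ {\it Step 2: the vanishing.}
The quotient $X_\Gamma=\M^p_{n,\C_p}/\Gamma\Q_p^\times$ is a proper smooth curve. It is the fibration over $[\PP^1_{\C_p}/\Delta_n]$ with profinite fibre $G/\Gamma\Q_p^\times$. As in \cite[\S6]{Sch}, it follows that $h_n^q(\pi_\Gamma)=H^q(X_\Gamma,\mathbb W)(1)$, where $\mathbb W$ is the finite local system defined by $W\otimes\zeta$. This vanishes for $q>2$. For $q=2$ it is dual to $H^0(X_\Gamma,\mathbb W^\vee)$.

Choose subgroups $\Gamma_0\supset\Gamma_1\supset\cdots$ of finite index in $\Gamma$, acting trivially on $\pi_0(\M^p_{n,\C_p})$, with $[\Gamma_i:\Gamma_{i+1}]=p$. The groups $H^0(X_{\Gamma_i},\mathbb W^\vee)$ increase and have bounded order, so they stabilize. From then on the trace maps between them are multiplication by $p$. Hence $\varinjlim_i h_n^2(\pi_{\Gamma_i})=0$, and we take $\tilde\pi=\varinjlim_i\pi_{\Gamma_i}$.
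\end{proof}

\begin{coro}\label{van}
{\rm(i)} $S^2(J)=0$, and $H^a(\Delta_n,S^1(J))=0$ for $a\ge2$ and $n$ large.

{\rm(ii)} $S^1(J')^{\check G_n}$ is $\varpi$-divisible for every $n$.
\end{coro}
\begin{proof}
For $n$ large, $\Delta_n$ has cohomological dimension $3$, and (i) follows from the spectral sequence. Since $S^0(J')=0$, the group in (ii) is $h_n^1(J')$. Its quotient by $\varpi$ embeds in $h_n^2(J'[\varpi])=0$.
\end{proof}

\subsection{Comparison with the Drinfeld tower}
By \cite[Th.~4.1, Rem.~4.2]{CDN}, $H^1(\M^p_{n,K},\OO/p^j)^\vee$ is a smooth representation of finite length if $p>2$. As noted there, the hypothesis on $p$ enters only through the globalization used for \cite[Prop.~4.3]{CDN}. That proposition says that $S^1(I(\chi_1,\chi_2))^{\G_K}\ne0$ forces $\chi_1$ or $\chi_2$ to be trivial on $\G_K$. It is a special case of Proposition \ref{PS}, so the finiteness holds for every $p$. In particular $\HH_n=\bigoplus_\B\HH_{n,\B}$, and
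\begin{equation}\label{gab}
\HH_{n,\B}=P\otimes_E\Hom_G(P,\HH_n)\qquad(n\le\infty).
\end{equation}

\begin{prop}\label{comp}
{\rm(i)} $\HH_n\to\HH_\infty^{\check G_n}$ has finite kernel and cokernel.

{\rm(ii)} There is an $E[\G\times\check G]$-linear map $S^1(J)\to\Hom_G(P,\HH_\infty)$. Its kernel and cokernel embed in the finite $E$-module $J[2]^{\SL_2}$.

{\rm(iii)} $\MM$ is of finite type over $Z[[\check G_1]]$.
\end{prop}
\begin{proof}
Write $H^i_\infty=H^i(\M_\infty/p^\Z,\OO/p^j(1))$ and $Q=\G_K\times\check G_n$. The spectral sequences of \cite[\S4.2]{CDN} give an exact sequence
$$0\to H^1(Q,H^0_\infty)\to H^1(\M^p_{n,K},\OO/p^j(1))\to(H^1_\infty)^Q\to H^2(Q,H^0_\infty).$$
The outer terms are finite, and they die when $Q$ shrinks. So the two middle inductive systems are isomorphic as ind-objects.

Pass to the limit over $K$ and $j$ only. By Shapiro's lemma, the outer terms become finite sums of the groups $H^a(\check G_n\cap\SL_1(D),L/\OO)$ with $a=1,2$. These are finite, by Lazard's theorem and Whitehead's lemmas. Taking $\zeta$-parts gives (i).

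For $\pi$ of finite length killed by $p^j$, \cite[Cor.~3.11 and proof of Cor.~3.13]{CDN} give an exact sequence
$$0\to H^1(\SL_2,\pi)(1)\to S^1(\pi)\to\Hom_G(\pi^\vee,H^1_\infty)\to H^2(\SL_2,\pi)(1),$$
whose outer terms are finite. The third term is therefore countable. The stabilizer in $Q$ of any of its elements is closed of countable index, hence open. So the third term equals $\Hom_G(\pi^\vee,\HH_\infty)$, and it is $\check G$-admissible.

Take the limit over $\pi\subset J$. This commutes with the cohomology of $\SL_2$, which is an amalgam of compact open subgroups. Since $J$ is divisible, $H^b(\{\pm1\},J)$ is $0$ or $J[2]$ for $b>0$. For $b=0$ it is $J$ or $J[2]$. These modules are acyclic for $\SL_2/\{\pm1\}$, because $J$ is injective and $\Q_p^\times\SL_2$ is open in $G$. So $H^b(\SL_2,J)$ is $0$ or $J[2]^{\SL_2}$ for $b>0$, which proves (ii).

Finally, $\Hom_G(P,\HH_\infty)[\gm]=\Hom_G(J[\gm]^\vee,\HH_\infty)$ is admissible. So (iii) follows from (ii) and Nakayama's lemma.
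\end{proof}

\subsection{The Cayley--Hamilton relation}\label{rational}
The functor $\Hom_G(P',-)$ kills finite $G$-modules. So Proposition \ref{comp} gives $S^1(J')^{\check G_n}=\Hom_G(P',\HH_n)$. By Corollary \ref{van}, the coinvariants $\MM'_n=\MM'_{\check G_n}$ have no $p$-torsion, and they form the $\OO$-dual of $\Hom_G(P',T_p\HH_n)$. Write
$$\MM'_n[1/p]=\bigoplus\nolimits_M\MM'(M)\otimes_L\JL(M)^*.$$
We use the following results from \cite[Th.~5.8, Th.~5.24(i) and the first half of the proof of Th.~5.24(ii)]{CDN}.

$\bullet$ If $M=\mathrm{Sp}\otimes\eta$ is special, $\MM'(M)$ is dual to $\Hom_G(P',(\mathrm{St}^{\rm cont}\otimes\eta)^*)\otimes\eta$.

$\bullet$ If $M$ is supercuspidal, $Z$ acts on $\MM'(M)$ through $R_{\B,M}$, which is a finite product of principal ideal domains \cite[Th.~0.1]{CDN2}. The fibre of $\MM'(M)$ at a closed point $x$ is dual to $\Hom_G(P',\boldsymbol\Pi(\rho_x)^*)\otimes\rho_x$, and $\rho_x$ is absolutely irreducible.

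These statements do not use $p>3$. They use $p>2$ only for the finiteness theorem above, and to regard $Z$ as a lattice in $R^{\rm ps}[1/p]$. By Theorem \ref{PT} they therefore hold for every $p$.

\begin{prop}\label{CH}
The action of $Z[[\G]]$ on $\MM'$ factors through $A$.
\end{prop}
\begin{proof}
Since $\MM'=\varprojlim\MM'_n$ and $\MM'_n$ has no $p$-torsion, it is enough to check \eqref{rel} on each $\MM'(M)$.

If $M$ is special, then $\zeta=\eta^2$, the group $\G$ acts by $\eta$, and $T$ acts by $\eta+\eta\eps$. So \eqref{rel} holds.

Suppose that $M$ is supercuspidal. By Theorem \ref{PT}, the fibres of $\MM'(M)$ all have dimension $2$ if $\B$ is supersingular, and $4$ otherwise. So $\MM'(M)$ is locally free over the reduced Jacobson ring $R_{\B,M}$. As \eqref{rel} holds on every fibre, it holds on $\MM'(M)$.
\end{proof}

\section{Factorization at infinite level}
By Proposition \ref{CH}, we may define
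$$N=\Hom_{E'\otimes_ZA}(\VV',\MM').$$
It is a submodule of a finite sum of copies of $\MM'$, so it is of finite type over the noetherian ring $Z[[\check G_1]]$. Its formation commutes with flat base change over $Z$. The aim of this chapter is the following result.

\begin{theo}\label{main}
There is an isomorphism $\MM\simeq\Hom_Z(\VV^\diamond,N)$ of compact $E[\G\times\check G]$-modules.
\end{theo}

If $\B$ is supersingular, then $E=Z$, $A=\mathrm M_2(Z)$ and $\VV=Z^2$, so the theorem is Morita equivalence. Until the end of its proof we assume that $\B$ is not supersingular, and we take $f_1,f_2$ as in Lemma \ref{alg}.

\subsection{Depth}
\begin{prop}\label{depth}
The sequence $(f_1,f_2)$ is regular on $\MM$.
\end{prop}
\begin{proof}
Let $\pi$ be any object of the block. Among the members of $\B$, only the characters have non-zero $S^2$, and $\SL_1(D)$ acts trivially on $S^2$ of a character. By d\'evissage, the subgroup $\mu_{p+1}\subset\SL_1(D)$, of order prime to $p$, acts trivially on $S^2(\pi)$. This subgroup is not central and the Lie algebra of $\SL_1(D)$ is simple, so its closed normal closure is open.

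Hence for $n$ large, independently of $\pi$, the group $\Delta=\Delta_n$ acts trivially on $S^2(\pi)$. We may also assume that Corollary \ref{van}(i) applies, and that $\Delta$ is an orientable Poincar\'e group of dimension $3$. Then $H^3(\Delta,-)$ is the functor of coinvariants.

By Lemma \ref{reg}, $f_1$ is surjective on $J$. So the cokernel of $f_1$ on $S^1(J)$ embeds in $S^2(J[f_1])$, and $\Delta$ acts trivially on it. It is zero because $H^3(\Delta,S^1(J))=0$.

The long exact sequence for $f_1$ and Corollary \ref{van}(i) now give $H^3(\Delta,S^1(J)[f_1])=0$. The module $S^1(J)[f_1]$ is a quotient of $S^1(J[f_1])$, and $f_2$ is surjective on $J[f_1]$. So the cokernel of $f_2$ on $S^1(J)[f_1]$ is a subquotient of $S^2(J[f_1,f_2])$. It vanishes for the same reason. The proposition is the dual of these two surjectivity statements.
\end{proof}

\subsection{Factorization outside codimension two}
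\begin{lemm}\label{EW}
Let $\pi$ be an object of the block whose socle has finite length. Then $\VV\otimes_E\Hom_G(\pi,J)=\V(\pi)^\vee$, and the natural map $\MM\otimes_E\Hom_G(\pi,J)\to S^1(\pi)^\vee$ is an isomorphism outside $V(\ga)$. This holds for supersingular blocks too.
\end{lemm}
\begin{proof}
As $E$ is noetherian, there is an exact sequence $0\to\pi\to J^r\to J^s$. Both statements are clear for $J$. The functor $\V$ is exact. The failure of $S^1$ to be left exact is measured by values of $S^0$, and these are killed by $\ga$.
\end{proof}

Choose a basis $v_0$ of $\VV'$ over $E'$. It is also a basis over $A$, and it defines an anti-isomorphism $\theta:A\to E'$ by $v_0\theta(a)=v_0a$. We use $\theta$ to regard right $E'$-modules as left $A$-modules. Then $\MM'$ is an $A$-bimodule, whose right action is the Galois action. The module $\VV'$ becomes the bimodule $A$, and
$$N=\{m\in\MM':\ am=ma\text{ for all }a\in A\}.$$

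\begin{lemm}\label{central}
Outside $V(\ga)$, the left and right actions of $A$ on $A^\ab\otimes_A\MM'$ coincide.
\end{lemm}
\begin{proof}
Put $U=(A^\ab)^\vee$. The representation $I(U)$ lies in the block. Its socle has finite length, by Frobenius reciprocity and the finiteness of Jacquet modules. Outside $V(\ga)$ the idempotent $e$ gives a Morita equivalence between $E$ and $E'$. There, Lemma \ref{EW} and \eqref{VI} identify $\Hom_G(I(U),J')$ with $A^\ab$ as an $(A^\ab,A)$-bimodule. By Lemma \ref{EW} again, $S^1(I(U))^\vee=A^\ab\otimes_A\MM'$. The left action is induced by the action on $U$ and the right action is the Galois action. They agree by Proposition \ref{PS}.
\end{proof}

\begin{prop}\label{local}
The evaluation map $\VV'\otimes_ZN\to\MM'$ is an isomorphism at every prime where $A$ is Azumaya, and at every prime not containing $(f_1,f_2)$.
\end{prop}
\begin{proof}
A bimodule over an Azumaya algebra is the tensor product of the algebra with the module of its central elements. This proves the first assertion.

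It remains to treat case (b) of Lemma \ref{alg}. Extend scalars to $R$, and put $\MM_{ij}=e_i\MM'_Re_j$. The element $t$ divides $f_1$, so it is injective on $\MM'_R$ by Proposition \ref{depth}. Hence left multiplication by $b$ is injective on $e_2\MM'_R$, and left multiplication by $c$ is injective on $e_1\MM'_R$.

The kernel of $A_R\to A_R^\ab$ is $bA_R+cA_R$. By Lemma \ref{central}, the off-diagonal components of $A^\ab\otimes_A\MM'_R$ vanish. This means that
$$\MM_{12}=b\,\MM_{22},\qquad\MM_{21}=c\,\MM_{11}.$$

Let $m\in\MM_{11}$. There is a unique $m'\in\MM_{22}$ with $mb=bm'$. Then $bm'c=mbc=tm=bcm$, so $m'c=cm$. Thus $m+m'$ commutes with $e_1,e_2,b,c$, and it is the unique element of $N_R$ with first component $m$. So $e_1:N_R\to\MM_{11}$ is bijective, and by symmetry so is $e_2:N_R\to\MM_{22}$. Therefore
$$\MM'_R=e_1N_R\oplus e_2N_R\oplus bN_R\oplus cN_R=A_R\otimes_RN_R.\qedhere$$
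\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
For a $Z$-module $X$, put $X^\sharp=\ker(X_{f_1}\oplus X_{f_2}\to X_{f_1f_2})$. This functor is left exact, and $X=X^\sharp$ if $(f_1,f_2)$ is regular on $X$. So $\MM=\MM^\sharp$ by Proposition \ref{depth}. The module $N$ is the kernel of a map between finite sums of copies of $\MM'$, so $N=N^\sharp$. In the same way $\Hom_Z(\VV^\diamond,N)=\Hom_Z(\VV^\diamond,N)^\sharp$.

Consider the natural $E[\G\times\check G]$-linear maps
$$\MM\longleftarrow(\VV'\otimes_{E'}eE)\otimes_ZN\longrightarrow\VV\otimes_ZN\longrightarrow\Hom_Z(\VV^\diamond,N).$$
Invert $f_1$ or $f_2$. Then $EeE=E$, so the second map is bijective. The first is bijective by Proposition \ref{local}. The module $\VV$ is now a summand of a sum of copies of $\VV'=A$, so it is projective by Lemma \ref{alg}. Hence the third map is bijective too.

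Applying $\sharp$ gives the required isomorphism. It is a homeomorphism because both sides are of finite type over $Z[[\check G_1]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The dual of Theorem \ref{main} is $S^1(J)\simeq\VV^\diamond\otimes_ZN^\vee$. Compose this with the map of Proposition \ref{comp}(ii), apply $P\otimes_E-$, and use \eqref{gab}. The module $J[2]^{\SL_2}$ is zero unless $p=2$ and $\B$ contains a character. In that case it is killed by $2$ and by $e$, so $P\otimes_EJ[2]^{\SL_2}$ is finite and killed by $2$.
\end{proof}

\begin{rema}
Let $x$ be an absolutely irreducible closed point of $\Spec Z[1/p]$. At $x$, the algebra $E$ is Morita equivalent to the Azumaya algebra $A$. The fibre of $\VV^\diamond$ at $x$ is therefore $\Hom_G(P,\boldsymbol\Pi(\rho_x)^*)\otimes\rho_x$. So the fibre of $\bP$ is $\boldsymbol\Pi(\rho_x)^*\otimes\rho_x$, as stated in the introduction.
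\end{rema}

\section{Factorization at finite level}
\subsection{Proof of Theorem \ref{Bth}}
(i) The first assertion is Proposition \ref{comp}(i). For the second, we first note that $N[1/2]$ is a direct summand of $\MM'[1/2]$ as a $Z[\check G]$-module. This is clear if $\B$ is supersingular. Otherwise, apply $\sharp$ to $T\otimes1:A\otimes N\to N$. We get a map $\MM'\to N$ which is multiplication by $2$ on $N$.

So the multiplicity $N(M)$ of $\JL(M)^*$ in $N_n[1/p]$ embeds in $\MM'(M)$. If $\B$ is not supersingular, its image consists of central elements.

If $M=\mathrm{Sp}\otimes\eta$, then $A$ acts on $\MM'(M)$ by $\V(\mathrm{St}^{\rm cont}\otimes\eta)=\eta\eps$ on the left, and by $\eta$ on the right. So $N(M)=0$. If $M$ is supercuspidal, $A$ is Azumaya at all points of $R_{\B,M}$, so $\MM'(M)=\VV'\otimes_ZN(M)$. The ranks found in the proof of Proposition \ref{CH} show that $N(M)$ is locally free of rank $1$ over $R_{\B,M}$. Hence it is free.

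\smallskip
(ii), (iii) Now $J=J'$ and $\ga=Z$. The module $\VV$ is free over $Z$, by Lemma \ref{alg} if $\B$ is not supersingular. So Theorem \ref{main} reads $\MM=\VV\otimes_ZN$. Hence $\MM_n=\VV\otimes_ZN_n$, and $N_n$ has no $p$-torsion by \S\ref{rational}. Moreover
$$\Hom_G(P,\HH_n[p^j])=S^1(J)^{\check G_n}[p^j]=\VV^\diamond\otimes_Z(N_n/p^j)^\vee,$$
which gives (ii) by \eqref{gab}. Part (iii) follows from Lemma \ref{EW}.\qed

\subsection{Restriction to a CM point}
From now on $\B$ is as in Theorem \ref{Cth}. Thus $\rho_\B=\chi_1\oplus\chi_2$ with $\chi_1/\chi_2\ne\eps^{\pm1}$, and $\B=\{I(\chi_1),I(\chi_2)\}$. We use the notation of \S\ref{geom}.

A basis $(1,\alpha)$ of $F$ over $\Q_p$ embeds $F^\times$ in $G$, and $F^\times/\Q_p^\times$ acts simply transitively on $G/B$. The map $Y\to\M$, $y\mapsto(y,\alpha y)$, induces a point $z:\Div^1_F\to\M/G$ which is fixed by $F^\times\subset\check G$. The stalk of $\F_\pi$ at $z$ is $\pi$. On it, $F^\times$ acts through its embedding in $G$, and $\G_F$ acts through the reciprocity map.

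Let $\Pi$ be an object of the block with a commuting smooth action of $\G$. Since $S^0(\Pi)=0$, we have $S^1(\Pi)^\G=H^1(\M/G,\F_\Pi(1))$. This gives an $F^\times$-equivariant map
$$z^*:S^1(\Pi)^\G\to H^1(F,\Pi(1)).$$

\begin{lemm}\label{CM}
The map $z^*$ is bijective for $\Pi=\Hom(\chi_i,I(\chi_i))$.
\end{lemm}
\begin{proof}
By \eqref{MB}, the source is $H^1(\Y\times\Div^1,\mathrm{pr}_1^*\mathbb L_{\chi_i})$. It embeds in $S^1(\Pi)$, so \eqref{pull} shows that $\mathrm{pr}_1^*$ identifies it with $H^1(\Y,\mathbb L_{\chi_i})$. The fibre of $\M/B\to\M/G$ over $z$ is $Y\times^{F^\times}G/B=\Y$. It is embedded in $\Y\times\Div^1$ as the graph of $\Y\to\Div^1$. So $z^*$ is restriction to a section of $\mathrm{pr}_1$, and it is inverse to $\mathrm{pr}_1^*$.
\end{proof}

Let $\CC=\Lambda^\vee$. This is the space of locally constant functions $\phi:F^\times\to L/\OO$ with $\phi(ax)=\zeta(a)\phi(x)$ for $a\in\Q_p^\times$. Choose $v_1\in P=J^\vee$ whose restriction to each $I(\chi_i)\subset J$ is evaluation at $1$. Define $\lambda:J\to\CC$ by $\lambda(u)(x)=v_1(xu)$. It is $F^\times$-equivariant, and it maps each $I(\chi_i)$ isomorphically onto $\CC[\varpi]$. For a left $A$-module $V$ of finite length, $z^*$ and $\lambda$ give a natural map
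$$\Phi_V:\Hom_\G(V,S^1(J))=S^1(\Hom_\OO(V,J))^\G\longrightarrow H^1(F,\Hom_\OO(V,\CC)(1)).$$

\begin{prop}\label{Iw}
The maps $\Phi_V$ are bijective. Their duals define an isomorphism $H^1_{\Iw}\simeq\MM$ of right $A\widehat\otimes\Lambda$-modules.
\end{prop}
\begin{proof}
The simple subquotients of $A\widehat\otimes\Lambda$ are, over $\bar k$, characters $\chi_i\bar\xi^{-1}$ of $\G_F$ with $\bar\xi|_{\Q_p^\times}=\zeta$. View them as characters of $F^\times$. Their restrictions to $\Q_p^\times$ are $\eps(\chi_1/\chi_2)^{\pm1}$, which is neither $1$ nor $\eps^2$. So they are neither trivial nor cyclotomic. It follows that $H^0(F,-)$ and $H^2(F,-)$ vanish on $A\widehat\otimes\Lambda$-modules $X$ of finite type. Hence $H^1(F,-)$ is exact on such modules, and
\begin{equation}\label{bc}
H^1(F,X)=H^1_{\Iw}\otimes_{A\widehat\otimes\Lambda}X.
\end{equation}
By Tate duality, the target of $\Phi_V$ is dual to $H^1(F,V\otimes\Lambda)$. So it is exact in $V$.

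The source is dual to $\MM\otimes_AV=N\otimes_ZV$. Since $S^0$ and $S^2$ vanish on the block, $S^1$ is exact there, and $\MM$ is flat over $E$ by Lemma \ref{EW}. As $E$ is free over $Z$, the summand $N$ of $\MM$ is flat over $Z$. So the source is exact in $V$ too.

We may therefore assume that $V=\chi_i$. The map $\VV\otimes_A\chi_i\to\V(I(\chi_i))^\vee\otimes_A\chi_i$ is a surjection between lines. By Theorem \ref{Bth}(iii), it follows that $\Hom_\G(\chi_i,S^1(J))=\Hom_\G(\chi_i,S^1(I(\chi_i)))$. So $\Phi_V$ is bijective, by Lemma \ref{CM} and the choice of $\lambda$. To conclude, dualize and take the limit over $V=A/\gm^jA$.
\end{proof}

\subsection{The Bloch--Kato conditions}
Let $(\rho,\xi)\in\mathscr X_n$, and enlarge $L$ so that both are defined over it. The representations $\rho\otimes\xi^{-1}$ and $\rho^*(1)\otimes\xi$ of $\G_F$ are Tate dual. They are potentially crystalline, with Hodge--Tate weights $0,1$ and non-integral Frobenius slopes. By \cite[\S3]{BK}, each has $\dim H^1=4$ and $H^1_f=H^1_g$ of dimension $2$. The two subspaces $H^1_f$ are exact annihilators of each other.

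By Proposition \ref{Iw} and \eqref{bc}, $\Phi$ identifies the $\xi$-eigenspace of $\Hom_\G(\rho,T_pS^1(J)[1/p])$ with $H^1(F,\rho^*(1)\otimes\xi)$.

\begin{lemm}\label{Hf}
If $c$ lies in this eigenspace and is fixed by $\check G_n$, then $\Phi(c)\in H^1_f$.
\end{lemm}
\begin{proof}
Choose a stable lattice $\rho^+$ and scale $c$ to be integral. Put $\Pi_j=\Hom_\OO(\rho^+/p^j,J)$. Then $c$ is a compatible system of torsors under the $\F_{\Pi_j}(1)$. These torsors have no automorphisms, because $S^0(\Pi_j)=0$. So they are canonically $\G\times\check G_n$-equivariant. Equivalently, they are $G$-equivariant $\Pi_j(1)$-torsors on $\M^p_{n,\Q_p}$. Push them out along $v\in P$ and pass to the limit. We get an extension $c_v$ of the trivial local system by $\rho^*(1)$ on $\M^p_{n,\Q_p}$.

Let $y\in\M_n^p(K)$ be the image of a point of $Y$, for a finite extension $K/F$ on which $\xi$ is trivial. Liu and Zhu proved that a $p$-adic local system on a geometrically connected rigid variety which is de Rham at one classical point is de Rham at all of them \cite[Th.~1.3]{LZ}. Apply this to the extension $c_v-c_v(y)$, which splits at $y$. As $\SL_2$ preserves the geometric components, we get
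$$c_v(gy)-c_v(y)\in H^1_g(K,\rho^*(1))\qquad(g\in\SL_2).$$
So the continuous linear map $P\to H^1/H^1_g$, $v\mapsto c_v(y)$, is $\SL_2$-invariant. It is zero, since $J^{\SL_2}=0$.

It remains to see that $c_{v_1}(y)$ is the restriction of $\Phi(c)$ to $\G_K$. As $c$ is an eigenvector, $\lambda z^*c$ extends canonically to a class on $\G_F\times F^\times/\Q_p^\times$, once $\CC$ is twisted by $\xi^{-1}$ on the second factor. The twisted module is coinduced for that factor, with invariants the eigenspace $\CC[\xi]$. So this class is inflated from $\Phi(c)$. The point $y$ corresponds to the subgroup $\{(w,\mathrm{rec}(w)^{-1}):w\in\G_K\}$, which acts trivially on $\CC$. Restricting to it and evaluating functions at $1$ gives $c_{v_1}(y)=\Phi(c)|_{\G_K}$. Hence $\Phi(c)\in H^1_g=H^1_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cth}]
Since $\MM=\VV\otimes_ZN$, the first isomorphism is Proposition \ref{Iw}. For the second we compute the kernel of $H^1_{\Iw}\to\MM_n=\VV\otimes_ZN_n$.

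Let $(\rho,\xi)\in\mathscr X_n$. Tensoring with $\rho\otimes\xi$ over $A\widehat\otimes\Lambda$ and using \eqref{bc} gives a surjection
$$H^1(F,\rho\otimes\xi^{-1})\to\MM_n\otimes_{A\widehat\otimes\Lambda}(\rho\otimes\xi).$$
Its kernel contains $H^1_f$, by the dual of Lemma \ref{Hf}. Its target has dimension at least $2$, by Theorem \ref{Bth}(i). So the kernel is exactly $H^1_f$.

Finally, $\MM_n$ has no $p$-torsion. By Theorem \ref{Bth}(i), $\MM_n[1/p]$ is a sum of free modules over the reduced Jacobson rings $R_{\B,M}$, on which $F^\times$ acts through a finite quotient. Hence $\MM_n$ embeds in the product of the $\MM_n\otimes_{A\widehat\otimes\Lambda}(\End(\rho)\otimes\xi)$ over $\mathscr X_n$. These are the quotients $H^1/H^1_f$ in the statement.
\end{proof}

\end{document}
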